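\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\sO}{\mathsf O}
\newcommand{\sJ}{\mathsf J}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\avg}[1]{\langle #1\rangle}
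\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\begin{document}

\title[The Bourgain--Spencer conjecture for degenerate conductances]{The Bourgain--Spencer conjecture for the random conductance model in a degenerate environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk on $\Z^d$, $d\ge3$, among i.i.d.\ conductances that may be unbounded and may vanish. We assume that the positive conductances percolate, and that they and their inverses have moments of all orders. The inverse of the averaged Green operator is a multiple of $\nabla^*B\nabla$, where $B$ is a convolution operator. We prove that the kernel of $B$ decays like $|x|^{-3d+\ve}$ and gains one power with every derivative. The exponent $3d$ cannot be improved. For uniformly elliptic conductances this settles the conjecture of Bourgain and Spencer in $d\ge3$, and the result also covers supercritical percolation clusters. The proof reduces the model to weak disorder by a single block-spin transformation.
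\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
Let $d\ge3$. We denote the edge $\{x,x+e_i\}$ of $\Z^d$ by $(x,i)$, so that functions on the edges are vector fields on $\Z^d$. Put $\nabla f(x,i)=f(x+e_i)-f(x)$ and let $\nabla^*$ be the adjoint of $\nabla$. Given conductances $\om_e\ge0$, the variable speed random walk is the Markov chain with generator $-\nabla^*\om\nabla$.

\begin{assumption}\label{ass}
The conductances are independent and identically distributed, and
\begin{enumerate}[(i)]
\item $\PP[\om_e>0]>p_c$, the threshold for bond percolation on $\Z^d$;
\item $\E[\om_e^p]<\infty$ and $\E[\om_e^{-p};\,\om_e>0]<\infty$ for all $1\le p<\infty$.
\end{enumerate}
\end{assumption}

Examples are uniformly elliptic conductances of any contrast, log-normal conductances, and Bernoulli percolation with any $p>p_c$.

Let $\cC$ be the infinite cluster of edges with positive conductance. Put $w=\one_{\cC}$ and $\theta=\PP[0\in\cC]$, and let $\om^\infty$ equal $\om$ on the edges of $\cC$ and zero elsewhere. For $x,y\in\cC$ let $G(x,y)$ be the expected time spent at $y$ by the walk started at $x$. Set $G(x,y)=0$ otherwise. The \emph{averaged Green function} is
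\[
g(x)=\E[G(0,x)].
\]

A random kernel $Y$ is \emph{stationary} if shifting the environment by $z$ replaces $Y(x,y)$ by $Y(x+z,y+z)$. Then $\E Y$ is a convolution operator, with symbol
\[
\avg{Y}(\xi)=\sum_{x}\E[Y(0,x)]\,e^{ix\cdot\xi},\qquad \xi\in\T^d=\R^d/2\pi\Z^d .
\]
For a deterministic convolution operator $h$ we write $h(x)=h(0,x)$ and $\hat h=\avg h$. The symbol of $\nabla$ is the column vector $D(\xi)=(e^{i\xi_j}-1)_{j\le d}$. Its length is comparable to the distance $|\xi|$ from $\xi$ to $0$. Define
\begin{equation}\label{eq:Gamma}
\Gamma=\begin{pmatrix}\Gamma_{11}&\Gamma_{12}\\ \Gamma_{21}&\Gamma_{22}\end{pmatrix}
=\begin{pmatrix}\avg{\om^\infty\nabla G\nabla^*\om^\infty}&\avg{\om^\infty\nabla G}\\ \avg{G\nabla^*\om^\infty}&\avg{G}\end{pmatrix}.
\end{equation}
We shall see that $\Gamma$ is an integrable function and that $\Gamma_{22}=\hat g$ is bounded below. The object of this paper is the convolution operator $B$ with the bounded $d\times d$ symbol
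\begin{equation}\label{eq:B}
\hat B=\avg{\om^\infty}+\Phi(\Gamma),\qquad \Phi(\Gamma):=-\Gamma_{11}+\Gamma_{12}\Gamma_{22}^{-1}\Gamma_{21}.
\end{equation}

This operator is the exact relation between mean field and mean current. Indeed, let a source $f$ and an applied field $F$ be deterministic and finitely supported. Then $u=G(f-\nabla^*\om^\infty F)$ solves $\nabla^*\om^\infty(F+\nabla u)=f$ on $\cC$. Put $\bar u=\theta^{-1}\E u$. The identities $D^*\Gamma_{12}=\theta$ and $\Gamma_{11}D=\avg{\om^\infty}D$ give
\begin{equation}\label{eq:ohm}
\E\big[\om^\infty(F+\nabla u)\big]=B(F+\nabla\bar u),\qquad \hat g=\frac{\theta^2}{D^*\hat BD}.
\end{equation}

\subsection{Results}
Homogenization replaces $B$ by the constant matrix $\hat B(0)$. Each further Taylor coefficient of $\hat B$ at the origin gives a more accurate effective equation for $\bar u$. The regularity of $\hat B$ therefore determines how well the averaged medium can be described by local equations. Below, $\nabla^k$ stands for any product of $k$ discrete derivatives.

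\begin{theorem}\label{thm:main}
Let $d\ge3$ and suppose that Assumption~\ref{ass} holds. For every $\ve\in(0,1)$ the symbol $\hat B$ belongs to $C^{2d-1,1-\ve}(\T^d)\cap C^\infty(\T^d\setminus\{0\})$, and for every $k\ge0$ there is $C<\infty$ such that
\begin{equation}\label{eq:main}
|\nabla^kB(x)|\le C\,(1+|x|)^{-3d-k+\ve},\qquad x\in\Z^d .
\end{equation}
\end{theorem}

\begin{corro}\label{cor:green}
Under the same assumptions there are smooth functions $g_0,\dots,g_{d-1}$ on $\R^d\setminus\{0\}$, with $g_i$ homogeneous of degree $2-d-2i$ and $g_0$ a positive multiple of $|x|^{2-d}$, such that for all $k\ge0$ and $\ve>0$,
\begin{equation}\label{eq:green}
\nabla^k\Big(g-\sum_{i=0}^{d-1}g_i\Big)(x)=O\big(|x|^{2-3d-k+\ve}\big)\qquad\text{as }|x|\to\infty .
\end{equation}
In particular, $|\nabla^kg(x)|\le C_k(1+|x|)^{2-d-k}$ for every $k$.
\end{corro}

The exponent in Theorem~\ref{thm:main} is the best possible.

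\begin{prop}\label{prop:sharp}
For every $\beta>3d$ there is $t\in(0,\frac12)$ such that $\sup_x|x|^\beta|B(x)|=\infty$ when $\om_e=1\pm t$ with probability $\frac12$ each.
\end{prop}

\begin{remark}
Some negative moment is needed even to have $g(0)<\infty$, because $G(0,0)\ge w(0)/\sum_{e\ni0}\om_e$. The proof of Theorem~\ref{thm:main} uses Assumption~\ref{ass} only through the construction in Section~\ref{sec:local}. It applies unchanged to uniformly elliptic conductances that are finite-range functions of an i.i.d.\ field, such as the site disorder of \cite{Bo18,KL19}. We do not treat $d=2$, and we do not know whether $\ve$ can be removed.
\end{remark}

The first term in \eqref{eq:green} is the subject of qualitative homogenization. For ergodic conductances with $p$ positive and $q$ negative moments, where $1/p+1/q<2/d$, Andres, Deuschel and Slowik proved a quenched invariance principle \cite{ADS15} and then a local limit theorem \cite{ADS16}. Bella and Sch\"affner \cite{BS20} extended the invariance principle to $1/p+1/q<2/(d-1)$. On percolation clusters, the leading asymptotics of $G$ are due to Barlow and Hambly \cite{BH09}. With independence one can ask for more than the first term. Quantitative estimates were obtained in \cite{GO11,AKM19} for uniformly elliptic media, in \cite{AD18,DG21} for percolation clusters, and in \cite{GQ26} for conductances satisfying moment conditions. Expansions in stationary correctors stop at relative order $d/2$, which is the order of the random fluctuations.

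Averages are more regular than individual realizations. In the uniformly elliptic case, Conlon and Naddaf \cite{CN00} and Delmotte and Deuschel \cite{DD05} estimated the first two derivatives of averaged Green functions and heat kernels. Bourgain \cite{Bo18}, building on unpublished work of Sigal, found that $B(x)=O(|x|^{-2d+\ve})$ for weak disorder. Kim and Lemm \cite{KL19} improved this to $O(|x|^{-3d+\ve})$, for a contrast that is small in terms of $\ve$. This corresponds to relative order $2d$, four times the order of the fluctuations. Keller and Lemm \cite{KeL21} deduced an expansion of $g$ and of finitely many of its derivatives in that regime.

The conjecture of Bourgain and Spencer, formulated in \cite{DGL19}, states that the same decay holds without any smallness assumption. The best non-perturbative result that we know is that of Duerinckx \cite{Du23}, who obtained half of the conjectured regularity in a uniformly elliptic Gaussian setting; see also \cite{DLP24}. Theorem~\ref{thm:main} with $k=0$ contains the conjecture for $d\ge3$. To our knowledge, no result of this kind was available for degenerate conductances.

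\subsection{The method}
We fix a length $r$ and integrate out all shorter scales. This is a block-spin transformation, in the spirit of \cite{GK80}. It expresses the Green operator exactly through a new conductance model, whose jumps have length about $r$ and whose rates are essentially independent beyond that distance.

The new model is weakly disordered: its rates have relative fluctuations at most $r^{-1/2+o(1)}$. This follows from an $\ell^\infty$ bound, an energy bound and a concentration inequality. The use of $\ell^\infty$ bounds to obtain some algebraic rate in $d\ge3$ goes back to Yurinskii \cite{Yu86}; see also \cite{CI03}. All losses in this step are polynomial in the contrast. We can therefore afford a contrast $r^{o(1)}$, which is what allows degenerate conductances.

We then expand the new model to a large but finite order $N$. The remainder is an arbitrarily high negative power of $r$. As in \cite{Bo18,KL19}, only irreducible terms contribute to $B$, and such a term must cross a long distance at least three times. This is the origin of the exponent $3d$. Since $N$ is fixed, a logarithmic loss at each order is harmless. We can thus bound the terms by absolute values, and no singular integral estimates are needed.

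The outcome is an approximation of $\hat B$ with error $r^{-M}$, for any $M$, by a symbol that has the required regularity up to a factor $r^C$. The key point is that $C$ does not depend on $M$. At frequency $\xi$ we may then choose $r=|\xi|^{-\ve}$.

Section~\ref{sec:main} states this approximation and derives the results from it. Section~\ref{sec:exp} proves it. The appendix contains three elementary facts from analysis. The letters $c$ and $C$ denote positive constants whose values may vary.

\section{Regularity of the averaged operator}\label{sec:main}

\subsection{Local approximation of the environment}\label{sec:local}
We use three standard facts about supercritical percolation. Each of the following events has probability at most $Ce^{-cL}$:
\begin{enumerate}[(P1)]
\item the cluster of $0$ is finite and has diameter at least $L$;
\item the distance from $0$ to $\cC$ exceeds $L$;
\item two given vertices at distance at most $2L+1$ lie in $\cC$, but their distance within $\cC$ exceeds $CL$.
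\end{enumerate}
For (P1) see \cite[Section 8.4]{Gr99}. The bound for (P2) follows from percolation in disjoint slabs \cite[Theorem 7.2]{Gr99}. For (P3), apply \cite[Theorem 1.1]{AP96} to each of the two vertices and a third vertex of $\cC$ at distance of order $L$.

We first fill the holes of $\cC$. Join each $x\notin\cC$, by an edge of conductance one, to its first neighbour that is closer to $\cC$ in the graph distance of $\Z^d$. Here neighbours are ordered in a translation invariant way. Adding these edges to $\om^\infty$ gives a stationary field $\bar\om$. The new edges form trees, each attached to $\cC$ at one vertex. By (P2) and the Borel--Cantelli lemma these trees are finite.

Finite trees do not change the Green function on $\cC\times\cC$, and they carry no current from sources in $\cC$. If $\bar G$ is the Green function of $\bar\om$, then
\[
\bar\om\nabla\bar Gw=\om^\infty\nabla G,\qquad
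\bar\om-\bar\om\nabla\bar G\nabla^*\bar\om=\om^\infty-\om^\infty\nabla G\nabla^*\om^\infty .
\]
So we may compute $B$ in the new network. From now on we write
\[
H=\nabla^*\bar\om\nabla,\qquad \sO f=(\bar\om\nabla f,\;wf),\qquad \Gamma=\avg{\sO\bar G\sO^*},
\]
and then $\hat B=\avg{\bar\om}+\Phi(\Gamma)$.

\begin{lemma}\label{lem:local}
For every large integer $L$ there are stationary fields $\om^L$ and $w^L$, with values in $[0,L]$ and $\{0,1\}$, with the following properties.
\begin{enumerate}[(i)]
\item $\om^L_{(x,i)}$ and $w^L(x)$ depend only on the conductances within distance $3L^2$ of $x$.
\item For every configuration, $H^L:=\nabla^*\om^L\nabla\ge\kappa\nabla^*\nabla$ with $\kappa=cL^{-2d-3}$.
\item We have $\om^L_e\le1+\om_e$ and $w^L\ge w$. Moreover, for every $A$,
\[
\ve_L:=\max_i\|\om^L_{(0,i)}-\bar\om_{(0,i)}\|_{L^3(\PP)}+\|w^L(0)-w(0)\|_{L^3(\PP)}=O(L^{-A}).
\]
\end{enumerate}
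\end{lemma}

\begin{proof}
Let $\cC^L$ be the set of vertices $x$ whose cluster reaches distance $L$ from $x$, and let $w^L$ be its indicator. Define a field $\om'$ as follows. An edge with $\om_e>0$ and both ends in $\cC^L$ receives the conductance $(\om_e\vee L^{-1})\wedge L$. A vertex outside $\cC^L$ but within distance $L$ of it is joined, with conductance one, to its first neighbour that is closer to $\cC^L$. All other edges receive zero. Put $\om^L_e=\om'_e$ if the ends of $e$ are joined by an $\om'$-open path of length at most $L^2$, and put $\om^L_e=1$ otherwise. Property (i) is clear.

The ends of every edge are now joined by a path of at most $L^2$ edges of conductance at least $1/L$. Each edge lies on at most $CL^{2d}$ of these paths. The Cauchy--Schwarz inequality gives (ii).

By (P1)--(P3), Assumption~\ref{ass}(ii) and a union bound, the following hold within distance $10L^2$ of the origin, except with probability $O(L^{-A})$. The sets $\cC^L$ and $\cC$ agree. Every vertex is within distance $L$ of $\cC$. Every positive conductance lies in $[1/L,L]$. Any two vertices of $\cC$ at distance at most $2L+1$ are joined in $\cC$ by at most $L^2/2$ edges. On this event $(\om^L,w^L)=(\bar\om,w)$ at the origin. H\"older's inequality now gives (iii).
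\end{proof}

By (ii) and the Nash inequality \cite{CKS87}, for every configuration,
\begin{equation}\label{eq:nash}
e^{-tH^L}(x,x)\le 1\wedge C(\kappa t)^{-d/2}.
\end{equation}

\subsection{Approximation by regular symbols}
For $\lambda\in(0,1]$ put $G_\lambda=(H+\lambda)^{-1}$ and $\Gamma_\lambda=\avg{\sO G_\lambda\sO^*}$. Put also $G_0=\bar G$ and $\Gamma_0=\Gamma$. A superscript $L$ denotes the same objects for $(\om^L,w^L)$.

\begin{lemma}\label{lem:stab}
The symbols $\Gamma$ and $\Gamma^L$ are integrable functions, and for $\lambda\in(0,1]$,
\begin{equation}\label{eq:stab}
\begin{gathered}
\|\Gamma_\lambda-\Gamma^L_\lambda\|_{L^\infty}\le C\lambda^{-2}\ve_L,\\
\|\Gamma-\Gamma_\lambda\|_{L^1}\le C\lambda^{1/8},\qquad
\|\Gamma^L-\Gamma^L_\lambda\|_{L^1}\le CL^C\lambda^{1/2}.
\end{gathered}
\end{equation}
For $\lambda\in[0,1]$, the blocks of both $\Gamma_\lambda$ and $\Gamma^L_\lambda$ satisfy, uniformly in $L$,
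\begin{equation}\label{eq:blocks}
\Gamma_{22}\ge\frac{c}{\lambda+|\xi|^2},\qquad |\Gamma_{11}|\le C,\qquad |\Gamma_{12}|+|\Gamma_{21}|\le C\,\Gamma_{22}.
\end{equation}
\end{lemma}

\begin{proof}
The kernel $\lambda G_\lambda$ is stationary, symmetric and nonnegative, and its row sums are at most one. Let $\tau_y$ denote the shift of the environment. By Jensen's inequality and stationarity, the map $Y\mapsto\sum_y\lambda G_\lambda(0,y)\,Y\circ\tau_y$ contracts every $L^p(\PP)$. The same holds for $G^L_\lambda$.

We have $G_\lambda-G^L_\lambda=G_\lambda(H^L-H)G^L_\lambda$. This identity is valid because $G_\lambda^L$ decays exponentially while $\bar\om$ grows at most polynomially. H\"older's inequality with three factors therefore gives
\begin{equation}\label{eq:compare}
\E\sum_x\big|\big(\sO G_\lambda\sO^*-\sO^LG^L_\lambda\sO^{L*}\big)(0,x)\big|\le C\lambda^{-2}\ve_L,
\end{equation}
and the same bound with $\sO$ and $\sO^L$ replaced by the identity. This proves the first estimate.

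By \eqref{eq:nash} and $d\ge3$,
\[
(G^L_0-G^L_\lambda)(0,0)\le C\int_0^\infty(1\wedge\lambda t)(\kappa t)^{-3/2}\,dt\le CL^C\lambda^{1/2}.
\]
Take $L$ to be a small power of $1/\lambda$. Then \eqref{eq:compare} gives $\E(G_{\lambda/2}-G_\lambda)(0,0)\le C\lambda^{1/4}$. Summing over dyadic values of $\lambda$, we find that $\Delta=G_0-G_\lambda$ satisfies $\E\Delta(0,0)\le C\lambda^{1/4}$. In particular $G_0$ is finite.

The kernel $\Delta$ is positive semidefinite. Also $\bar\om\nabla G_\lambda\nabla^*\bar\om\le\bar\om$ as quadratic forms, for all $\lambda\ge0$. Hence the diagonal entry of $\sO\Delta\sO^*$ at an edge $e=\{x,y\}$ is at most
\[
\bar\om_e\wedge2\bar\om_e^2\big(\Delta(x,x)+\Delta(y,y)\big)\le 2\bar\om_e^{3/2}\big(\Delta(x,x)+\Delta(y,y)\big)^{1/2},
\]
whose mean is $O(\lambda^{1/8})$. The symbols $\Gamma_\lambda$ increase as $\lambda\downarrow0$. The $L^1$ norm of a positive semidefinite symbol is controlled by the trace of its kernel at the origin. So $\Gamma_\lambda$ converges in $L^1$ to $\Gamma$ at the stated rate. The same argument applies to $\Gamma^L_\lambda$, where $\om^L\le L$.

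For deterministic, finitely supported $f$ and $u$ we have
\[
(wf,G_\lambda wf)\ge2(wf,u)-(u,(H+\lambda)u).
\]
Taking expectations and optimizing over $u$ gives $\Gamma_{22}\ge\theta^2/(\lambda+C|D|^2)$. The form inequality above gives $|\Gamma_{11}|\le C$. Positivity gives $|\Gamma_{12}|^2\le C\Gamma_{22}\le C\Gamma_{22}^2$. By Lemma~\ref{lem:local}(iii), the same bounds hold for $\Gamma^L_\lambda$.
\end{proof}

The map $\Phi$ is Lipschitz on every convex set of the form
\[
\{\operatorname{Re}\Gamma_{22}\ge c,\ |\Gamma_{12}|+|\Gamma_{21}|\le C\operatorname{Re}\Gamma_{22}\},
\]
because its derivative is bounded there. For suitable $c$ and $C$, this set contains a fixed neighbourhood of all matrices that satisfy \eqref{eq:blocks}.

We now introduce a large integer $r$. We write $X\prec Y$ if $|X|\le C_\eta r^\eta Y$ for every $\eta>0$. We call $X$ \emph{negligible} if $X=O(r^{-A})$ for every $A$. The implied constants may depend on the law of $\om$, on the orders of derivatives and moments, and on the integers $M$ and $N$ below. They do not depend on $r$, on positions, on frequencies or on the configuration. \emph{A letter $C$ in an exponent depends only on $d$ and on the number of derivatives taken, and never on $M$ or $N$.}

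For each $k$ we have $\ve_{\lceil r^{1/k}\rceil}\le r^{-k}$ when $r$ is large. Letting $k$ grow slowly with $r$, we obtain integers $L=L(r)$ such that
\begin{equation}\label{eq:L}
L\prec1,\qquad\kappa^{-1}\prec1,\qquad\ve_L\ \text{is negligible}.
\end{equation}
We fix this choice. The following proposition is proved in Section~\ref{sec:exp}.

\begin{prop}\label{prop:key}
Let $M\ge1$ and $\cD_r=\{\xi\in\T^d:|\xi|>r^{-M}\}$. For all large $r$ there is a smooth matrix-valued function $B_r$ on $\cD_r$ such that
\[
\int_{\cD_r}|\hat B-B_r|\,d\xi=O(r^{-M}),\qquad
\partial^\alpha B_r(\xi)\prec r^C\big(1+|\xi|^{2d-|\alpha|}\big)
\]
for every multi-index $\alpha$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:green}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $k\ge1$ and $\eta\in(0,1)$, and let $M\ge2/\eta$ be large in terms of them. Let $\xi_0\ne0$, put $t=|\xi_0|$, and let $W$ be the ball of radius $t/4$ about $\xi_0$. Put $r_i=2^i\lceil C_0t^{-\eta}\rceil$ for $i\ge0$. If $C_0$ is large, then Proposition~\ref{prop:key} applies to every $r_i$, and $W\subset\cD_{r_i}$. We also have $1/t\le r_i^{1/\eta}$. So the differences $h_i=B_{r_{i+1}}-B_{r_i}$ satisfy
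\[
\|h_i\|_{L^1(W)}\le Cr_i^{-M},\qquad\|h_i\|_{C^{k+1}(W)}\le Cr_i^{K},
\]
where $K\ge1/\eta$ depends on $d$, $k$ and $\eta$ but not on $M$.

Apply Lemma~\ref{lem:app}(iii) with $\tau=\frac14r_i^{-K-1}$. If $M\ge(K+1)(k+d)+1$, it gives $\|h_i\|_{C^k(W)}\le C/r_i$. Thus $B_{r_i}$ converges in $C^k(W)$. The limit equals $\hat B$ almost everywhere, and its distance from $B_{r_0}$ is at most $C$. Hence
\[
|\partial^\alpha\hat B(\xi_0)|\le Ct^{-C\eta}\big(1+t^{2d-|\alpha|}\big),\qquad|\alpha|\le k .
\]
Since $k$ and $\eta$ are arbitrary, $\hat B$ is smooth away from $0$, and for every $\ve\in(0,1)$,
\begin{equation}\label{eq:symbol}
|\partial^\alpha\hat B(\xi)|\le C|\xi|^{2d-|\alpha|-\ve},\qquad|\alpha|\ge2d .
\end{equation}

Integrating this bound along paths that avoid the origin shows that $\hat B\in C^{2d-1,1-\ve}(\T^d)$. Subtract from $\hat B$ its Taylor polynomial of degree $2d-1$ at $0$, multiplied by a smooth cutoff. The subtracted symbol has a rapidly decaying kernel. The remainder satisfies \eqref{eq:symbol} for all $\alpha$. Lemma~\ref{lem:app}(ii) now gives \eqref{eq:main}.
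\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:green}]
Put $m=D^*\hat BD=\theta^2/\hat g\ge0$. This function is invariant under the symmetries of the lattice. Hence $m(\xi)=\sigma|\xi|^2+O(|\xi|^4)$ for some $\sigma\ge0$. We first show that $\sigma>0$ and that $m$ has no zero other than $0$.

By Lemma~\ref{lem:local}(ii), $\Gamma^L_{22}\le\kappa^{-1}\avg{w^L(\nabla^*\nabla)^{-1}w^L}$. The covariance of $w^L$ has range $CL^2$, so $\Gamma^L_{22}\prec|\xi|^{-2}$. By \eqref{eq:stab}, with $\lambda$ an arbitrary negative power of $r$, the norm $\|\Gamma-\Gamma^L\|_{L^1}$ is negligible. So the integral of $\hat g$ over a ball of radius $1/r$ is $\prec r^{2-d}$ if the centre is $0$. It is $\prec r^{-d}$ if the centre is a fixed $\xi_0\neq0$.

If $\sigma=0$, the first integral is at least $cr^{4-d}$. If $m(\xi_0)=0$, then $m(\xi)\le C|\xi-\xi_0|^2$, and the second integral is at least $cr^{2-d}$. Both are impossible.

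Near $0$, the theorem and its proof show that $m$ is an even polynomial of degree at most $2d$, plus a remainder whose derivatives of order $\alpha$ are $O(|\xi|^{2d+2-\ve-|\alpha|})$. Expanding $1/m$ geometrically, we find
\[
\hat g=\chi\sum_{i=0}^{d-1}h_i+h,\qquad |\partial^\alpha h(\xi)|\le C|\xi|^{2d-2-\ve-|\alpha|}.
\]
Here $\chi$ is a smooth cutoff near $0$. The function $h_i$ is smooth away from $0$ and homogeneous of degree $2i-2$, and $h_0=\theta^2/(\sigma|\xi|^2)$.

Let $g_i$ be the inverse Fourier transform of $h_i$ on $\R^d$. Away from the origin it is smooth and homogeneous of degree $2-d-2i$. It differs from the transform of $\chi h_i$ by a function that decays rapidly at infinity. Lemma~\ref{lem:app}(ii), applied to $h$, gives \eqref{eq:green}.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $\om=1+t\zeta$ with independent uniform signs $\zeta_e$, and write $B_t$ for $B$. We recall the series used in \cite{Bo18,KL19}. Let $\Pi=\nabla(\nabla^*\nabla)^{-1}\nabla^*$ and $P^\perp=1-\E$. These are commuting orthogonal projections on square integrable random fields. For deterministic $F\in\ell^2$, the field $F'=(1+t\Pi P^\perp\zeta)^{-1}F$ differs from $F$ by a centred gradient, and $\nabla^*\om F'$ is deterministic. By \eqref{eq:ohm}, extended by continuity, $B_tF=\E[\om F']$. Therefore
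\[
B_t=1+\sum_{n\ge1}(-1)^nt^{n+1}\,\E\big[\zeta(\Pi P^\perp\zeta)^n\big].
\]
The series converges in operator norm for complex $|t|<1$, and it is even in $t$.

Let $e=(0,1)$ and $e'=(ne_2,1)$ with $n\ge1$. In the $(e,e')$ entry, the first nonzero term comes from the sequence of edges $e,e',e,e'$. It equals $-t^4\Pi(e,e')^3$. So the functions $f_n(t)=t^{-4}B_t(e,e')$ are holomorphic and uniformly bounded on $|t|\le\frac12$. Corollary~\ref{cor:green} for $\om\equiv1$ gives $|\Pi(e,e')|\ge cn^{-d}$ for large $n$. Hence $|f_n(0)|\ge cn^{-3d}$.

Suppose that the proposition fails for some $\beta>3d$. Then the sets
\[
E_k=\{t\in(-\tfrac12,\tfrac12):|f_n(t)|\le kn^{-\beta}\text{ for all }n\}
\]
increase to $(-\frac12,\frac12)\setminus\{0\}$. For nonreal $z$ with $|z|<\frac12$, let $\mathfrak h_k(z)$ be the harmonic measure of $E_k$ in the half-disc that contains $z$. The two-constants theorem gives
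\[
\log|f_n(z)|\le C_k-\beta\,\mathfrak h_k(z)\log n.
\]
Average this over a circle $|z|=\eta$. By subharmonicity, $\log|f_n(0)|\le C_k-\beta\bar{\mathfrak h}\log n$, where $\bar{\mathfrak h}$ is the mean of $\mathfrak h_k$ on the circle. As $k\to\infty$ and then $\eta\to0$, this mean tends to one. So we can arrange $\beta\bar{\mathfrak h}>3d$, which is a contradiction.
\end{proof}

\section{Expansion after a block-spin transformation}\label{sec:exp}
In this section we prove Proposition~\ref{prop:key}. We fix $M$ and set
\[
s=r^{-9M},\qquad\lambda=r^{-2}\frac{s}{1+s}.
\]
We work with the fields of Lemma~\ref{lem:local} for $L=L(r)$, and we write $H$ and $\sO$ for $H^L$ and $\sO^L$. Thus $H\ge\kappa\nabla^*\nabla$ and all conductances are at most $L$. A \emph{configuration} still means a value of the original i.i.d.\ field.

\subsection{The block-spin transformation}
Let $\varphi\ge0$ be smooth, even and supported in the unit ball, with $\varphi(0)>0$. Let $S$ be the convolution operator whose kernel is proportional to $\varphi(x/r)$ and has total mass one. Then $0\le S(x)\le Cr^{-d}$, and $\hat S\ge\frac12$ for $|\xi|\le c/r$. By Poisson summation,
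\begin{equation}\label{eq:S}
|\partial^\alpha\hat S(\xi)|\le Cr^{|\alpha|}(1+r|\xi|)^{-A}\qquad\text{for all }\alpha,A .
\end{equation}

Put $\Gamma^S=\avg{\sO(H+\lambda S^4)^{-1}\sO^*}$. Since $0\le S^4\le1$, we have $\Gamma^L_\lambda\le\Gamma^S\le\Gamma^L$. By Lemma~\ref{lem:stab} and \eqref{eq:L}, the symbol $\Gamma^S$ satisfies \eqref{eq:blocks}, and
\begin{equation}\label{eq:GS}
\|\Gamma-\Gamma^S\|_{L^1}=O(r^{-M}).
\end{equation}

Define
\[
G_*=(H+r^{-2}S^4)^{-1},\qquad U=r^{-2}SG_*S,\qquad T=SUS,\qquad \sJ=r^{-2}\sO G_*S .
\]
From $H\ge\kappa\nabla^*\nabla$ we get the operator inequalities
\begin{equation}\label{eq:T}
0\le T\le\frac{r^{-2}S^4}{\kappa\nabla^*\nabla+r^{-2}S^4}\le1 .
\end{equation}
Hence $R=S(1+s-T)^{-1}S$ has norm at most $1/s$. We have $H+\lambda S^4=G_*^{-1}-r^{-2}(1+s)^{-1}S^4$. The Woodbury formula therefore gives the exact identity
\begin{equation}\label{eq:wood}
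\sO(H+\lambda S^4)^{-1}\sO^*=\sO G_*\sO^*+r^2\,\sJ R\,\sJ^* .
\end{equation}

Let $\vartheta=c(\kappa/L)^{1/2}$ with $c$ small, and put $\ell=r\vartheta^{-1}(\log r)^2$. Then $r\le\ell\prec r$.

\begin{lemma}\label{lem:CT}
For every configuration,
\[
\|G_*\|\prec r^2,\qquad G_*(x,y)\prec r^2e^{-\vartheta|x-y|/r},\qquad G_*\one=r^2\one.
\]
If two configurations agree within distance $2\ell$ of $x$, then $\sum_y|G_*(x',y)-G'_*(x',y)|$ is negligible for $|x'-x|\le r+1$.
\end{lemma}

\begin{proof}
We have $\kappa|D|^2+r^{-2}\hat S^4\ge c\kappa r^{-2}$, which gives the norm bound.

For the decay we use the Combes--Thomas argument. Let $\psi$ be bounded, with Lipschitz constant $\vartheta/r$. Conjugating $H+r^{-2}S^4$ by $e^\psi$ changes its symmetric part by the kernel
\[
(H+r^{-2}S^4)(x,y)\big(\cosh(\psi(x)-\psi(y))-1\big).
\]
The absolute row sums of this kernel are at most $CL\vartheta^2r^{-2}$. By the choice of $\vartheta$, the symmetric part is still at least $c\kappa r^{-2}$. So $\|e^\psi G_*e^{-\psi}\|\prec r^2$, and the pointwise bound follows.

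The rows of $G_*$ are thus summable, and $(H+r^{-2}S^4)\one=r^{-2}\one$ gives $G_*\one=r^2\one$. For the last claim use $G_*-G_*'=G_*(H'-H)G_*'$. By Lemma~\ref{lem:local}(i), $H'-H$ vanishes within distance $\ell$ of $x$. The tails of $G_*$ beyond distance $\ell/2$ are negligible.
\end{proof}

In particular $U\one=T\one=\one$. So $1-T$ is the Laplacian of a new conductance model, with the possibly signed rates $T(x,y)$. Its disorder is
\[
V=U-\E U,
\]
a symmetric kernel with $V\one=0$.

\subsection{Weak disorder}

\begin{lemma}\label{lem:conc}
For every configuration $U(x,y)\prec r^{-d}$. For every $p<\infty$,
\[
\|V(x,y)\|_{L^p(\PP)}\prec r^{-d-1/2}.
\]
\end{lemma}

\begin{proof}
Put $S_x=S(\cdot-x)$ and $u_x=r^{-2}G_*S_x$, so that $U(x,y)=(S_x,u_y)$. We claim that for every configuration,
\begin{equation}\label{eq:u}
\|u_x\|_2\prec r^{-d/2},\qquad\|\nabla u_x\|_2^2\prec r^{-d-2},\qquad\|u_x\|_\infty\prec r^{-d}.
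\end{equation}
The first bound follows from $\|S_x\|_2\le Cr^{-d/2}$ and Lemma~\ref{lem:CT}. It also gives $U(x,y)\prec r^{-d}$. The second follows from $\kappa\|\nabla u_x\|_2^2\le r^{-2}(u_x,S_x)$. For the third, note that $Hu_x=r^{-2}(S_x-S^4u_x)$ and $\|S^4u_x\|_\infty\le\|S_0\|_2\|u_x\|_2$. So $\|Hu_x\|_\infty\prec r^{-d-2}$. Now write
\[
u_x=e^{-r^2H}u_x+\int_0^{r^2}e^{-tH}Hu_x\,dt .
\]
By \eqref{eq:nash}, $e^{-r^2H}$ maps $\ell^2$ to $\ell^\infty$ with norm $\prec r^{-d/2}$. The semigroup also contracts $\ell^\infty$. This proves \eqref{eq:u}.

Change the original conductance of one edge $b$ to an arbitrary value, and mark the new objects by a prime. Then $\om^L$ changes only within distance $CL^2$ of $b$, and by at most $L$. By the resolvent identity and the sup bound for $u_y'$,
\[
U(x,y)-U'(x,y)=r^2\big(u_x,(H'-H)u_y'\big)\prec r^{2-d}\sum_{|e-b|\le CL^2}|\nabla u_x(e)| .
\]
Squaring and summing over $b$, we obtain for every configuration
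\[
\sum_b\sup\big(U(x,y)-U'(x,y)\big)^2\prec r^{4-2d}\|\nabla u_x\|_2^2\prec r^{2-3d}.
\]

We use the following inequality \cite[Theorem 6.7]{BLM13}. If a function $Z$ of finitely many independent variables satisfies $\sum_b\sup(Z-Z')^2\le v$ everywhere, then $\PP[|Z-\E Z|>t]\le2e^{-t^2/2v}$. Apply it conditionally on the conductances at distance more than $2\ell$ from $x$. By Lemma~\ref{lem:CT}, the conditional mean differs negligibly from the mean. So $\|V(x,y)\|_{L^p}\prec r^{1-3d/2}$, and $r^{1-3d/2}\le r^{-d-1/2}$ because $d\ge3$.
\end{proof}

For a stationary kernel $Y$ put $\tn{Y}_p=\sum_x\|Y(0,x)\|_{L^p(\PP)}$, summing also over vector components. By H\"older's inequality, $\tn{Y_1\cdots Y_n}_p\le\prod_i\tn{Y_i}_{np}$. We call $Y$ \emph{local} if $Y(x,y)$ vanishes for $|x-y|>C\ell$ and depends only on the conductances within distance $C\ell$ of $x$. Write $\sJ=(\sJ_1,\sJ_2)$ according to the two components of $\sO$.

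\begin{lemma}\label{lem:loc}
There are bounded, stationary, local kernels $q$, $j$ and $a$ such that the operator norms of
\[
V-\nabla^*q\nabla,\qquad\sJ_1-j\nabla,\qquad\sJ_2-a
\]
are negligible, uniformly in the configuration. For every $p<\infty$,
\[
\tn{q}_p\prec r^{3/2},\qquad\tn{j}_p+\tn{a}_p\prec r^C .
\]
\end{lemma}

\begin{proof}
Choose shortest lattice paths from $x$ to $y$ in a translation invariant way. Let $\gamma_{xy}$ be the unit flow along this path, so that $(\gamma_{xy},\nabla f)=f(y)-f(x)$. Since $V$ is symmetric and $V\one=0$, and since $\sJ_1\one=0$, we have
\[
(f,Vf)=-\tfrac12\sum_{x,y}V(x,y)(\gamma_{xy},\nabla f)^2,\qquad
\sJ_1f(e)=\sum_y\sJ_1(e,y)(\gamma_{xy},\nabla f),
\]
where $e=(x,i)$. Let $\cF_x$ be generated by the conductances within distance $2\ell$ of $x$. Define
\begin{gather*}
q(e,e')=-\tfrac12\sum_{|x-y|\le\ell}\E[V(x,y)\,|\,\cF_x]\,\gamma_{xy}(e)\gamma_{xy}(e'),\\
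j((x,i),e')=\sum_{y:\,|y-x|\le\ell}\E[\sJ_1((x,i),y)\,|\,\cF_x]\,\gamma_{xy}(e'),\\
a(x,y)=\one_{|x-y|\le\ell}\,\E[\sJ_2(x,y)\,|\,\cF_x].
\end{gather*}
By Lemma~\ref{lem:CT}, the errors have negligible absolute row and column sums. The same lemma gives the bounds on $j$ and $a$. By stationarity and Lemma~\ref{lem:conc},
\[
\tn q_p\le C\sum_{|y|\le\ell}|y|^2\,\|V(0,y)\|_{L^p}\prec r^{3/2}.\qedhere
\]
\end{proof}

The deterministic counterpart of $R$ is $K=S(1+s-\E T)^{-1}S$. Its symbol is $\hat K=\hat S^2/\nu_0$, where $\nu_0=1+s-\avg T$. Put $\tau_0=\sqrt s/r$ and
\[
\Psi(z)=r^{-2}(r+|z|)^{-d}(1+\tau_0|z|)^{-3}.
\]
Then $\sum_z\Psi(z)\le Cr^{-2}\log(1/s)\prec r^{-2}$.

\begin{lemma}\label{lem:K}
We have $s+(1\wedge r^2|\xi|^2)\prec\nu_0$ and $\hat K|D|^2\prec r^{-2}$. For every $k\ge0$,
\[
\nabla^kK(z)\prec(r+|z|)^{2-k}\,\Psi(z).
\]
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eq:T}. By Lemmas~\ref{lem:CT} and~\ref{lem:conc}, $\partial^\alpha\avg T\prec r^{|\alpha|}$. Since $\avg T$ is even, its first derivatives are also $\prec r^2|\xi|$. Together with \eqref{eq:S}, these bounds give
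\[
\partial^\alpha\hat K\prec r^{-2}(|\xi|+\tau_0)^{-2-|\alpha|}(1+r|\xi|)^{-A}\qquad\text{for all }\alpha,A .
\]
Split $\hat K$ smoothly into pieces on which $|\xi|+\tau_0$ is of order $\tau$, for dyadic $\tau\ge\tau_0$. By integration by parts, the contribution of such a piece to $\nabla^kK(z)$ is
\[
\prec r^{-2}\tau^{d-2+k}(1+r\tau)^{-A}(1+\tau|z|)^{-A}.
\]
Since $d-2+k>0$, the sum over $\tau$ satisfies the stated bound.
\end{proof}

Thus $\nabla K\nabla^*$ has $\ell^1$ norm $\prec r^{-2}$, while $q$ has norm $\prec r^{3/2}$. Each order of perturbation theory therefore gains a factor $r^{-1/2+o(1)}$.

\subsection{Irreducible diagrams}
A \emph{chain} is a sequence $(X_0,\dots,X_n)$ with $X_0\in\{q,j,a\}$, $X_n\in\{q,j^*,a^*\}$, and $X_i=q$ for $0<i<n$. We also allow $n=0$, with $X_0$ any one of these kernels. We call $0,\dots,n$ the \emph{vertices} of the chain.

Between $X_{i-1}$ and $X_i$ we place the \emph{line} $K_i=\nabla K\nabla^*$. We omit $\nabla$ if $X_{i-1}=a$, and we omit $\nabla^*$ if $X_i=a^*$. Let $b_i$ be the number of omitted derivatives and put $b=\sum_ib_i\le2$. By Lemma~\ref{lem:K},
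\begin{equation}\label{eq:line}
\nabla^kK_i(z)\prec(r+|z|)^{b_i-k}\,\Psi(z).
\end{equation}

The moment--cumulant formula gives $\E[X_0K_1X_1\cdots K_nX_n]=\sum_\pi W_\pi$. The sum runs over all partitions $\pi$ of the vertices into blocks, and
\begin{equation}\label{eq:W}
W_\pi(x)=\sum\ \prod_{P\in\pi}\operatorname{cum}\big(X_i(y_i,y_i'):i\in P\big)\prod_{i=1}^nK_i(z_i),\qquad z_i=y_i-y_{i-1}' .
\end{equation}
Here we sum over all positions with $y_0=0$ and $y_n'=x$, and over the internal vector components. Each cumulant is translation invariant and is bounded by $C_n\prod_{i\in P}\|X_i(y_i,y_i')\|_{L^{n+1}}$. By locality, it vanishes unless all its positions are within distance $C_n\ell$ of each other.

We call $\pi$ \emph{irreducible} if, for each $1\le i\le n$, some block meets both $\{0,\dots,i-1\}$ and $\{i,\dots,n\}$. Let $I(X_0,\dots,X_n)$ be the sum of $W_\pi$ over the irreducible partitions. This is a Boolean cumulant; compare \cite{Le02}. Every partition splits uniquely into consecutive irreducible ones. Hence $\avg{X_0K_1\cdots K_nX_n}$ is a sum over all ways of cutting the chain into consecutive pieces. Each term is the ordered product of the symbols $\hat I$ of the pieces and the symbols $\hat K_i$ of the cut lines.

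Summing absolute values along a chain that contains $m$ copies of $q$ gives
\begin{equation}\label{eq:l1}
\sum_x|I(x)|\prec(r/s)^Cr^{-m/2}.
\end{equation}
If the chain consists only of these $m$ copies, it gives
\begin{equation}\label{eq:l1q}
\sum_x|I(x)|\prec r^{2-m/2}.
\end{equation}
The next lemma is the source of the exponent $3d$. Its mechanism, three long lines, is the one identified for weak disorder in \cite{KL19}.

\begin{lemma}\label{lem:diag}
For every chain and every $k\ge0$,
\[
\nabla^kI(x)\prec r^C(1+|x|)^{-3d+b-k}.
\]
The exponent $C$ does not depend on the length of the chain.
\end{lemma}

\begin{proof}
For $n=0$ the claim follows from locality. Let $n\ge1$ and fix an irreducible partition $\pi$. We use one summation rule repeatedly. Consider a piece of the chain, with each $X_i$ replaced by its $L^{n+1}$ norm and each line replaced by $\Psi$. If one position in the piece is fixed, then the sum over all its other positions is $\prec r^C$. Indeed, the factor $r^{3/2}$ of each $q$ is compensated by the factor $r^{-2}$ of a line, with a bounded number of exceptions.

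\emph{Step 1: a uniform bound.} Split the sum \eqref{eq:W} according to which $z_i$ is longest, and call this one $z_*$. By \eqref{eq:line}, the product of the lines is $\prec(r+|z_*|)^b\prod_i\Psi(z_i)$. Since $b<d$, we have $(r+|z_*|)^b\Psi(z_*)\le1$. Deleting this line leaves two pieces, one fixed at $0$ and one fixed at $x$. So $W_\pi(x)\prec r^C$ for all $x$. This proves the claim for $|x|\le C_n\ell$, with any fixed $C_n$.

\emph{Step 2: short and long lines.} Now let $|x|\ge C_n\ell$ and put $\rho=|x|/C_n\ge\ell$, where $C_n$ is large. Use a smooth cutoff to split each $K_i$ into a \emph{short} part, supported in $|z|\le2\rho$, and a \emph{long} part, supported in $|z|\ge\rho$. The long part still satisfies \eqref{eq:line}. We fix one of the $2^n$ resulting terms, and we keep $\rho$ fixed when taking differences in $x$.

Say that two vertices are in the same \emph{group} if they are linked by a sequence of blocks of $\pi$ and short lines. Positions in one group lie within $|x|/2$ of each other, if $C_n$ is large. So the term vanishes near $x$ unless $0$ and $n$ are in different groups. We assume that they are.

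To replace $x$ by $x+h$, translate by $h$ all positions in the group of $n$. This leaves every cumulant and every short line unchanged. It only shifts the arguments of some long lines by $\pm h$. By the discrete Leibniz rule, the $k$ derivatives in $x$ therefore fall on long lines, and each gains a factor $\rho^{-1}$. Let $z_*$ now be the longest of the long lines. Short lines have length at most $2|z_*|$. So it remains to bound the sum in which the product of the lines is replaced by
\begin{equation}\label{eq:major}
\rho^{-k}(r+|z_*|)^b\prod_i\Psi(z_i),
\end{equation}
and in which the long lines have length at least $\rho$. We again split this sum according to which line is $z_*$.

\emph{Step 3: three lines can be deleted.} Form the multigraph whose nodes are the groups and whose edges are the long lines. Let $v$ be the number of groups. The chain traverses every edge exactly once, from the group of $0$ to the group of $n$. No edge is a bridge, since $\pi$ is irreducible. The two end groups have odd degree, hence degree at least three. All other groups have degree at least two. So there are at least $v+1$ edges.

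Identify the two end groups. The resulting multigraph is connected, has $v-1$ nodes, and has no bridge. It therefore has a spanning tree that avoids the line $z_*$. This tree has $v-2$ edges, so at least three long lines lie outside it. Delete $z_*$ and two more of these lines. Their contribution to \eqref{eq:major}, together with the prefactor, is at most $C\rho^{-3d+b-k}$.

The chain now falls into four pieces. The first is fixed at $0$ and the last at $x$. The spanning tree is intact, so every vertex is still linked to $0$ or to $n$ by lines and blocks. We can thus order the two middle pieces so that each shares a block with an end piece or with the preceding middle piece. Once the earlier positions are given, this block confines one position of the piece to a set of $O(\ell^d)$ sites. The summation rule, applied to the four pieces, gives a total factor $\prec r^C$. The term is therefore $\prec r^C\rho^{-3d+b-k}$.
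\end{proof}

For $\mu\ge0$, let $\cS^\mu$ be the class of $r$-dependent smooth functions on $\cD_r$, scalar or matrix-valued, such that
\[
\partial^\alpha h\prec r^C\big(1+|\xi|^{\mu-|\alpha|}\big)\qquad\text{for all }\alpha .
\]
On $\cD_r$ we have $\log|\xi|\prec1$. So Lemma~\ref{lem:diag} and Lemma~\ref{lem:app}(i) show that
\begin{equation}\label{eq:Iclass}
\hat I\in\cS^{2d-b}.
\end{equation}

The classes $\cS^\mu$ decrease as $\mu$ increases. By the Leibniz and chain rules, each of them is closed under sums and products, and under $h\mapsto1/h$ when $|h|\ge r^{-C}$. Since $D(0)=0$, and since $s\le|\xi|^2$ on $\cD_r$,
\begin{equation}\label{eq:rules}
D_i\,\cS^\mu\subset\cS^{\mu+1},\qquad\overline{D_i}\,\cS^\mu\subset\cS^{\mu+1},\qquad s\,\cS^\mu\subset\cS^{\mu+2}.
\end{equation}
By \eqref{eq:S} and Lemma~\ref{lem:CT}, the symbols $\hat S$ and $\avg{\sO G_*\sO^*}$ belong to every $\cS^\mu$.

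\subsection{Proof of Proposition~\ref{prop:key}}
Let $N$ be a large integer, to be chosen in terms of $M$. Put $Q=\nabla^*q\nabla$ and $\tilde\sJ=(j\nabla,a)$.

\emph{Step 1: finite expansion.} The resolvent identity reads $R=K+RVK$. Iterating it gives
\[
R=\sum_{n=0}^NK(VK)^n+R(VK)^{N+1}.
\]
Insert this in \eqref{eq:wood}. All factors have operator norms that are polynomial in $r$. By Lemma~\ref{lem:loc}, we may therefore replace $V$ by $Q$ and $\sJ$ by $\tilde\sJ$ in the resulting formula, at negligible cost.

The kernel
\[
Y=(QK)^{N+1}\tilde\sJ^*=\nabla^*q\,(\nabla K\nabla^*q)^N\,\nabla K\tilde\sJ^*
\]
satisfies $\tn Y_2\prec(r/s)^Cr^{-N/2}$. For deterministic $f$, Minkowski's inequality gives $\E\|Yf\|_2^2\le\tn Y_2^2\|f\|_2^2$. Since $\|R\|\le1/s$, we conclude that, uniformly in $\xi$,
\begin{equation}\label{eq:finite}
\Gamma^S-\avg{\sO G_*\sO^*}-r^2\sum_{n=0}^N\big\langle\tilde\sJ K(QK)^n\tilde\sJ^*\big\rangle\prec(r/s)^Cr^{-N/2}.
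\end{equation}

\emph{Step 2: resummation.} Write $q^n$ for $n$ consecutive copies of $q$ in a chain. For $z\in\mathbb C$ define
\begin{gather*}
\Sigma(z)=\sum_{n=1}^Nz^nD^*\hat I(q^n)D,\qquad \nu(z)=\nu_0-\hat S^2\Sigma(z),\\
Z_1(z)=\sum_{n=0}^Nz^n\hat I(j,q^n)D,\qquad Z_2(z)=\avg a+\sum_{n=1}^Nz^n\hat I(a,q^n)D,\\
Z_1'(z)=\sum_{n=0}^Nz^nD^*\hat I(q^n,j^*),\qquad Z_2'(z)=\avg{a^*}+\sum_{n=1}^Nz^nD^*\hat I(q^n,a^*),\\
\Lambda(z)=\avg{\sO G_*\sO^*}+r^2\sum_{n=0}^Nz^n\begin{pmatrix}\hat I(j,q^n,j^*)&\hat I(j,q^n,a^*)\\ \hat I(a,q^n,j^*)&\hat I(a,q^n,a^*)\end{pmatrix}.
\end{gather*}
Let $Z$ be the column $(Z_1,Z_2)$ and $Z'$ the row $(Z_1',Z_2')$. Put
\begin{equation}\label{eq:Gr}
\Gamma^r(z)=\Lambda+r^2Z\,\frac{\hat K}{1-\hat K\Sigma}\,Z'=\Lambda+\frac{r^2\hat S^2}{\nu}\,ZZ' .
\end{equation}
By the decomposition of chains into irreducible pieces, the Taylor polynomial of degree $N$ of $\Gamma^r(z)$ is
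\[
\avg{\sO G_*\sO^*}+r^2\sum_{n=0}^Nz^n\big\langle\tilde\sJ K(QK)^n\tilde\sJ^*\big\rangle.
\]

Let $|z|\le r^{1/4}$. By \eqref{eq:l1q} and Lemma~\ref{lem:K}, we have $\hat K\Sigma(z)\prec r^{-1/4}$. So $|\nu(z)|\ge\nu_0/2$ for large $r$. By \eqref{eq:l1}, it follows that $\Gamma^r(z)\prec(r/s)^C$ on this disc. By Cauchy's estimates, at $z=1$ the function differs from its Taylor polynomial by a quantity $\prec(r/s)^Cr^{-N/4}$. From now on $z=1$. In view of \eqref{eq:finite}, we can fix $N$ so large that
\begin{equation}\label{eq:close}
\|\Gamma^r-\Gamma^S\|_{L^\infty}=O(r^{-M}).
\end{equation}

Define $B_r=\avg{\om^L}+\Phi(\Gamma^r)$. Both $\Gamma$ and $\Gamma^S$ satisfy \eqref{eq:blocks}. The Lipschitz property of $\Phi$, together with \eqref{eq:L}, \eqref{eq:GS} and \eqref{eq:close}, therefore gives $\int_{\cD_r}|\hat B-B_r|=O(r^{-M})$.

\emph{Step 3: regularity.} It remains to show that $\Phi(\Gamma^r)\in\cS^{2d}$. When we insert \eqref{eq:Gr} in the definition of $\Phi$, the poles $1/\nu$ cancel:
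\begin{equation}\label{eq:Phi}
\Phi(\Gamma^r)=-\Lambda_{11}+\frac{\nu\Lambda_{12}\Lambda_{21}+r^2\hat S^2\big(\Lambda_{12}Z_2Z_1'+Z_1Z_2'\Lambda_{21}-\Lambda_{22}Z_1Z_1'\big)}{\nu\Lambda_{22}+r^2\hat S^2Z_2Z_2'} .
\end{equation}
By \eqref{eq:Iclass} and \eqref{eq:rules},
\[
\Lambda_{11}\in\cS^{2d},\qquad\Lambda_{12},\Lambda_{21}\in\cS^{2d-1},\qquad\Lambda_{22}\in\cS^{2d-2},\qquad Z_2,Z_2'\in\cS^{2d}.
\]
Moreover $Z_1=Y_1D$ and $Z_1'=D^*Y_1'$ with $Y_1,Y_1'\in\cS^{2d}$.

The kernel $\E T(0,\cdot)$ is even and has sum one. Hence
\[
1-\avg T=\tfrac12\sum_y\E T(0,y)\,|e^{iy\cdot\xi}-1|^2.
\]
Write $e^{iy\cdot\xi}-1$ as a telescoping sum along the path $\gamma_{0y}$. This shows that $1-\avg T=D^*Y_0D$, where $\partial^\alpha Y_0\prec r^{2+|\alpha|}$. So $\nu=s+D^*Y_2D$ with $Y_2\in\cS^{2d}$. By \eqref{eq:rules}, multiplication by $\nu$ maps $\cS^{2d-2}$ into $\cS^{2d}$.

It follows from \eqref{eq:rules} that every term in the numerator and in the denominator of \eqref{eq:Phi} lies in $\cS^{2d}$. The denominator equals $\nu\Gamma^r_{22}$. On $\cD_r$ we have $\lambda\le|\xi|^2$, so \eqref{eq:blocks} and \eqref{eq:close} give $|\Gamma^r_{22}|\ge c|\xi|^{-2}$. By Lemma~\ref{lem:K}, $1\wedge r^2|\xi|^2\prec|\nu|$. So the denominator has modulus at least $1/r$ for large $r$. Therefore $\Phi(\Gamma^r)\in\cS^{2d}$.

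The number of factors in each term of \eqref{eq:Phi} does not depend on $N$, and neither does the exponent in Lemma~\ref{lem:diag}. So the exponents of $r$ in the final bounds depend only on $d$ and $\alpha$. \qed

\appendix
\section{Technical estimates}

\begin{lemma}\label{lem:app}
\begin{enumerate}[(i)]
\item Let $\mu>0$. If $|\nabla^kh(x)|\le(1+|x|)^{-d-\mu-k}$ for all $k\le|\alpha|+1$, then for $\xi\neq0$,
\[
|\partial^\alpha\hat h(\xi)|\le C\big(1+|\xi|^{\mu-|\alpha|}\big)\big(1+\big|\log|\xi|\big|\big).
\]
\item Let $\mu>-d$. If $|\partial^\alpha\hat h(\xi)|\le C_\alpha|\xi|^{\mu-|\alpha|}$ on $\T^d\setminus\{0\}$ for all $\alpha$, then for all $k$,
\[
|\nabla^kh(x)|\le C_k(1+|x|)^{-d-\mu-k}.
\]
\item Let $W$ be a ball and let $\tau\le1$ be at most its radius. Then
\[
\|h\|_{C^k(W)}\le C\tau^{-k-d}\|h\|_{L^1(W)}+C\tau\|h\|_{C^{k+1}(W)},
\]
where $C$ depends only on $d$ and $k$.
\end{enumerate}
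\end{lemma}

\begin{proof}
(i) Split $h$ smoothly into pieces supported where $1+|x|$ is of order $\rho$, for dyadic $\rho\ge1$. Summing by parts $|\alpha|+1$ times, we see that such a piece contributes at most
\[
C\rho^{|\alpha|-\mu}\big(1\wedge(\rho|\xi|)^{-|\alpha|-1}\big)
\]
to $\partial^\alpha\hat h(\xi)$. Now sum over $\rho$.

(ii) Split $\hat h$ smoothly into pieces supported where $|\xi|$ is of order $\tau$, for dyadic $\tau\le1$. By integration by parts, such a piece contributes at most $C_A\tau^{d+\mu+k}(1+\tau|x|)^{-A}$ to $\nabla^kh(x)$, for every $A$. Now sum over $\tau$.

(iii) Each point of $W$ lies in a ball $W'\subset W$ of radius $\tau$. Let $P$ be the Taylor polynomial of degree $k$ of $h$ at that point. Then
\[
\|P\|_{L^1(W')}\le\|h\|_{L^1(W)}+C\tau^{d+k+1}\|h\|_{C^{k+1}(W)}.
\]
By scaling and the equivalence of norms on polynomials of degree at most $k$, we have $\|P\|_{C^k(W')}\le C\tau^{-k-d}\|P\|_{L^1(W')}$.
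\end{proof}

\end{document}
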